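\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{{\rm ex}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Local absorbing boundary conditions of polylogarithmic size\\
for symmetric hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{hw}, {\sc Hagstrom} and {\sc Warburton} showed that, for the wave equation, a plane artificial
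boundary can be made transparent up to a tolerance $\eps$ and until a time $T$ with polylogarithmically many
{\it local} auxiliary equations. Their construction does not extend to general anisotropic media. We prove that
{\it every} symmetric hyperbolic system with constant coefficients, in two or three space dimensions, admits
such boundary conditions. The auxiliary unknowns solve transport equations along the boundary with fixed
velocities, and the energy of the solution never exceeds its initial value. The number of unknowns is
$O(\log^2 (T/\eps))$ in two dimensions, where the exponent is {\it optimal}, and $O(\log^{14} (T/\eps))$ in three.
We surround the singularities of the transparent condition by characteristic cones of scalar hyperbolic
operators, and we damp these operators with their {\sc Leray}-{\sc G{\aa}rding} multipliers.
\end{abstract}

\noindent {\small {\bf AMS classification:} 35L50, 65M12, 41A20, 32E30.}

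\noindent {\small {\bf Keywords:} hyperbolic systems, absorbing boundary conditions, stability, multipliers,
rational approximation.}
\bigskip

The space dimension $d$ equals $2$ or $3$. Points are written $(x,y) \in \R \times \R^{d-1}$, and
$\Omega:=\{x<0\}$. The variables dual to $(t,y)$ are $\zeta=(\omega,\eta) \in \C \times \C^{d-1}$, with the convention
$\widehat v(\zeta)=\int_0^\infty \! \int e^{i\omega t-i\eta \cdot y} \, v \, dy \, dt$. We set
\[
\cT:=\{\zeta \in \C^d \, , \ \Im \omega>|\Im \eta|\} \, ,\qquad \cK:=\{z \in \C \, , \ \Im z \le -|z|/4\} \, .
\]
For a polynomial $D(\zeta)$ we write $D':=\partial_\omega D$. Vectors carry the Hermitian norm, and matrices the
induced norm. The positive constants $c,C$ may change at each occurrence. They depend only on the hyperbolic
system or, in Section \ref{section2}, only on the function being approximated.

\section{Introduction}

\subsection{Motivation and a reminder on multipliers}

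To compute waves in an unbounded medium, one introduces an artificial boundary. The condition which makes this
boundary transparent is nonlocal in time and space. Since the work of {\sc Engquist} and {\sc Majda} \cite{em},
one tries to replace it by differential equations on the boundary. These should yield a stable problem, and their
number should grow slowly with the accuracy and with the length of the simulation, see the survey \cite{hagstrom}.

For the wave equation the problem is well understood. {\sc Trefethen} and {\sc Halpern} \cite{th} determined
which rational approximations of the transparent symbol are well-posed. {\sc Alpert}, {\sc Greengard} and
{\sc Hagstrom} \cite{agh} reached a polylogarithmic cost with conditions that remain nonlocal in space. The
complete radiation conditions of \cite{hw} are local and need $O(\log (1/\eps) \, \log T)$ auxiliary unknowns when
the sources stay at a fixed distance from the boundary. High order local conditions have also been studied for
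scalar anisotropic and convective waves \cite{bgh}, isotropic elasticity \cite{baffet}, special classes of
anisotropic elastic media \cite{sg,rabinovich} and the Maxwell equations \cite{liu}.

These constructions use the particular form of the dispersion relation. In a general system, the normal phase and
group velocities can have opposite signs. This also destabilizes classical perfectly matched layers \cite{bfj};
see \cite{dk,hkw} for recent accounts. In three dimensions the glancing set is moreover a curved cone, which may
have cusps and crossings. One can always discretize the exterior up to a distance of order $T$, but the cost is then
polynomial in $T$. To our knowledge, the existence of stable local conditions of polylogarithmic size has remained
open for general systems, and already for general anisotropic elasticity. We prove it here for a plane boundary.
\bigskip

Our tool is the multiplier of {\sc Leray} and {\sc G{\aa}rding} \cite{leray,garding}. If a polynomial $D$ has roots
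$\omega_k$ with respect to $\omega$, and if $D_k:=D/(\omega-\omega_k)$, then $D'=\sum_k D_k$ and
\begin{equation}
\label{balance}
\Im \big( D \, \overline{D'} \big)=\sum_k \Im (\omega-\omega_k) \, |D_k|^2 \, .
\end{equation}
The factors $D_k$ are in general nonlocal, but the multiplier $D'$ is local. {\sc Coulombel} \cite{jfc} adapted this
identity to multistep difference schemes, and turned the multiplier into an auxiliary {\it dissipative} boundary
operator. We borrow that idea, and apply it to scalar operators which act along the boundary. By \eqref{balance}, if
$D$ is hyperbolic and $\mu>0$, then $D+i\mu D'$ is a stable local operator. Its resonances lie at a distance of about
$\mu$ below each well separated sheet of $\{D=0\}$. We shall choose the polynomials $D$ so that these sheets follow
the singularities of the transparent condition.

\subsection{The main result}

We consider the system
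\begin{equation}
\label{system}
\partial_t u+A \, \partial_x u+\sum_{k=1}^{d-1} B_k \, \partial_{y_k} u=0 \, ,\qquad u|_{t=0}=u_0 \, ,
\end{equation}
under a single hypothesis.

\begin{assumption}[Symmetric hyperbolicity]
\label{ass}
The matrices $A$, $B_k$ are constant, real and symmetric.
\end{assumption}

Let $B(\eta):=\sum_k \eta_k B_k$. After a dilation of $y$ and an orthogonal change of unknown, we have
$\|B(\eta)\| \le |\eta|$ for real $\eta$, and $A={\rm diag} \, (A_+,-A_-,0)$ with $A_\pm$ positive definite. The outgoing
and incoming traces are
\[
a:=A_+^{1/2} \, u_+|_{x=0} \, ,\qquad b:=A_-^{1/2} \, u_-|_{x=0} \, .
\]
If one of the blocks $A_\pm$ is absent, the condition $b=0$ is transparent, so we suppose that both are present.
Let $\|\cdot\|_t$ be the norm of $L^2((0,t) \times \R^{d-1})$. We use the classical theory of dissipative boundary
problems, see \cite[Chapter 3]{bs}: for $u_0$ and $b$ in $L^2$, the system \eqref{system} in $\Omega$ has a unique
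solution which is continuous in time with values in $L^2(\Omega)$, and
\begin{equation}
\label{energy}
\|u(t)\|_{L^2(\Omega)}^2+\|a\|_t^2=\|u_0\|_{L^2(\Omega)}^2+\|b\|_t^2 \, .
\end{equation}

\begin{definition}[Local boundary condition]
A local boundary condition of size $J$ is a system
\begin{equation}
\label{abc}
\begin{cases}
\partial_t \psi_l+v_l \cdot \nabla_y \psi_l=(E_1 \psi+E_2 \, a)_l \, ,& l=1,\dots,J \, ,\\
b=E_3 \psi+E_4 \, a \, ,& \psi|_{t=0}=0 \, ,
\end{cases}
\end{equation}
for scalar unknowns $\psi_l(t,y)$, with velocities $v_l \in \R^{d-1}$ and constant real matrices $E_1,\dots,E_4$.
\end{definition}

\begin{definition}[Stability and accuracy]
The condition \eqref{abc} is {\rm energy stable} if, for all $u_0 \in L^2(\Omega)$, the problem \eqref{system},
\eqref{abc} has a unique solution, with $a,b \in L^2(\R_+ \times \R^{d-1})$, with $\psi(t)$ bounded in $L^2$, and with
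\[
\forall \, t \ge 0 \, ,\quad \|u(t)\|_{L^2(\Omega)} \le \|u_0\|_{L^2(\Omega)} \, .
\]
It is {\rm $(\eps,T)$-accurate} if, for all $u_0 \in H^1(\R^d)$ vanishing outside $\Omega$,
\[
\sup_{0 \le t \le T} \|u(t)-u^\ex(t)\|_{L^2(\Omega)} \le \eps \, \|u_0\|_{H^1} \, ,
\]
where $u^\ex$ solves \eqref{system} in the whole space.
\end{definition}

\begin{theorem}
\label{main}
Under Assumption \ref{ass}, there exist $C>0$ and $c_1,\dots,c_d \in \R^{d-1}$ such that, for all $T \ge 1$ and
$\eps \in (0,1/2]$, there is an energy stable and $(\eps,T)$-accurate local boundary condition with velocities in
$\{c_1,\dots,c_d\}$ and of size
\[
J \le C \, \log^2 (T/\eps) \quad \text{if } d=2 \, ,\qquad J \le C \, \log^{14} (T/\eps) \quad \text{if } d=3 \, .
\]
The exponent $2$ is optimal: for the system \eqref{wave} below and $\eps$ small, every energy stable and
$(\eps,1/\eps)$-accurate local boundary condition has size $J \ge c \, \log^2(1/\eps)$.
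\end{theorem}

The boundary may be characteristic, the multiplicities of the characteristics may vary, and the support of the data
may touch the boundary. The principal part of \eqref{abc} is diagonal, and its speeds do not depend on $\eps$ or $T$.

The proof rests on an approximation result for algebraic functions of several variables, Theorem \ref{approx} below.
Polylogarithmic degrees come from clustering poles geometrically near singularities, an idea due to {\sc Newman}
\cite{newman}. The difficulty here is that the poles must form an algebraic surface in $(\omega,\eta)$ which avoids a
whole tube, since this is what locality, stability and bounded speed require. Section \ref{section2} constructs such
surfaces. Section \ref{section3} converts the approximants into boundary conditions.

\subsection{Examples}

The two-dimensional wave equation corresponds to
\begin{equation}
\label{wave}
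A=\begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix} \, ,\qquad B_1=\begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix} \, .
\end{equation}
The transparent condition is $\widehat b=\cR \, \widehat a$ with $\cR=\eta/(\omega+\sqrt{\omega^2-\eta^2})$. It is
singular on the lines $\omega=\pm \eta$. For any system with $d=2$ the singular set is a finite union of lines, so
transport operators suffice to follow it. This accounts for the better exponent in that case.

The velocity-stress equations of a homogeneous elastic solid, with any positive definite stiffness tensor, satisfy
Assumption \ref{ass} after a linear change of unknown. So do the Maxwell equations in a crystal, and the Euler and ideal
magnetohydrodynamics equations linearized at a constant state. Theorem \ref{main} applies to all of them, for every
orientation of the boundary.

\section{The Leray-G{\aa}rding method for rational approximation in a tube}
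\label{section2}

In this section, $f$ is a scalar holomorphic function on $\cT$ which is algebraic over $\C(\zeta)$ and satisfies
$f(\lambda \zeta)=f(\zeta)$ for $\lambda>0$. The last equality extends to all $\lambda \in \C$ such that
$\lambda \zeta \in \cT$, because these form a convex set. We put $\kappa:=2$ if $d=2$ and $\kappa:=7$ if $d=3$.

\begin{theorem}
\label{approx}
There exist $\Lambda \ge 1$ and $C>0$ such that, for all $\delta \in (0,1/2]$, there are polynomials $P,Q$ of degree
at most $C \log^\kappa (1/\delta)$ which satisfy $Q \ne 0$ and $|f-P/Q| \le \delta$ on
\[
K_\delta:=\big\{ \zeta \in \C^d \, , \ |\zeta| \le 1 \, , \ \Im \omega \ge \Lambda \, |\Im \eta|+\delta \big\} \, .
\]
\end{theorem}

\subsection{Hyperbolic polynomials and their multipliers}

A real homogeneous polynomial $D$ of positive degree is called {\it $\Lambda$-hyperbolic} if $D(1,0) \ne 0$ and if,
for real $\eta$, all roots of $D(\cdot,\eta)$ lie in $[-\Lambda|\eta|,\Lambda|\eta|]$.

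\begin{lemma}[The multiplier inequality]
\label{multiplier}
Let $D$ be $\Lambda$-hyperbolic and let $m:=\Im \omega-\Lambda|\Im \eta|>0$. Then $D'(\zeta) \ne 0$ and
$\Im (D/D')(\zeta) \ge m/\deg D$.
\end{lemma}

\begin{proof}
A homogeneous hyperbolic polynomial does not vanish at points whose imaginary part lies in its hyperbolicity cone
\cite{garding59}. Here that cone contains $\{\omega>\Lambda|\eta|\}$. Hence the roots of $D(\cdot,\eta)$ satisfy
$\Im (\omega-\omega_k) \ge m$. By \eqref{balance}, $\Im (D\overline{D'}) \ge m \sum_k |D_k|^2$. This quantity is
positive, and it is at least $m|D'|^2/\deg D$ by the Cauchy-Schwarz inequality.
\end{proof}

Thus $D/D'$ has a sign on a whole tube, while near a simple sheet of $\{D=0\}$ it is a defining function for that
sheet. We now show that a piece of the sheet can be prescribed with exponential accuracy.

Let $d=3$. We fix $\omega_* \in \R$ and use the projective coordinates
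\begin{equation}
\label{chart}
w:=\omega/\eta_2-\omega_* \, ,\qquad p:=\eta_1/\eta_2 \, .
\end{equation}
An {\it arc} is a convergent Puiseux series $g(p)=O(|p|)$ in $p$, or in $-p$, with real coefficients. We regard it as a
holomorphic function on a small half-disc $\{|p|<r_0, \ \pm \Re p>0\}$, where $g'=O(1)$ and $g''=O(1/|p|)$.

\begin{lemma}[Following an arc]
\label{arc}
Let $g$ be an arc. There exist $\Lambda,c_0>0$ with the following property. For every odd $N \ge 3$ and every small
real $p_0$ in the domain of $g$, there is a $\Lambda$-hyperbolic polynomial $D$ of degree $N$ such that, wherever
$\eta_2 \ne 0$ and
\begin{equation}
\label{patch}
|p-p_0|+|w-g(p)| \le c_0 \, N^{-3} \, |p_0| \, ,
\end{equation}
we have $D' \ne 0$ and
\[
\big| D/D'-\beta \, \eta_2 \, (w-g(p)) \big| \le 2^{-N} |\eta_2| \quad \text{for some } \beta \in \C
\text{ with } |\beta-1| \le 1/20 \, .
\]
\end{lemma}

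\begin{proof}
Let $\rho:=c \, N^{-2}|p_0|$, and set
\[
X:=\frac{p-p_0}{\rho} \, ,\qquad Y:=\frac{w-g(p_0)-g'(p_0)(p-p_0)}{\rho} \, .
\]
Then $w-g(p)=\rho \, (Y-h(X))$, where $h$ is holomorphic on $|X| \le 1$ and real for real $X$. The bound on $g''$ gives
$|h| \le 1/(20N^2)$ if $c$ is small.

The Chebyshev polynomial of degree $N$ reads $T_N(Y)=\sum_{j \text{ odd}} t_j Y^j$, with $|t_1|=N$ and
$|t_j|=N(N^2-1^2)(N^2-3^2) \cdots (N^2-(j-2)^2)/j! \le N^j/j!$. We introduce
\[
E(X,Y):=\sum_{j \text{ odd}} t_j \, Y^j \, (1+X^2)^{(N-j)/2} \, ,\qquad \Psi(X):=E(X,h(X)) \, .
\]
Note that $E$ is a polynomial. For $|X| \le 1$ we have
\[
|\Psi(X)| \le (1+|X|^2)^{N/2} \sinh (N|h(X)|) \le N^{-1} \, (1+|X|^2)^{N/2} \, .
\]
Let $\pi(X)$ be the sum of the terms of degree less than $N/2$ in the Taylor series of $\Psi$. By the Cauchy
inequalities on the circle of radius $\min (|X|,1)$, each term is bounded by $N^{-1}(1+|X|^2)^{N/2}$ if $|X| \le 1$, and
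by $N^{-1}(2|X|)^{N/2}$ if $|X| \ge 1$. Therefore
\begin{equation}
\label{boundpi}
\forall \, X \in \R \, ,\quad |\pi(X)| \le (1+X^2)^{N/2} \, .
\end{equation}

The quantities $Z:=\rho \eta_2$, $ZX$ and $ZY-\omega$ are real linear forms in $\eta$, with coefficients bounded
independently of $N$ and $p_0$. Hence
\[
D:=Z^N \big( E(X,Y)-\pi(X) \big)
\]
is a real homogeneous polynomial in $\zeta$, with leading term $2^{N-1}\omega^N$. For real $\eta$ with $\eta_2 \ne 0$, the
equation $D=0$ reads $T_N(Y/\sqrt{1+X^2})=\pi(X)/(1+X^2)^{N/2}$. By \eqref{boundpi}, all its roots $Y$ are real and
satisfy $|Y| \le \sqrt{1+X^2}$. The case $\eta_2=0$ follows by continuity. Thus $D$ is $\Lambda$-hyperbolic, with
$\Lambda$ independent of $N$ and $p_0$.

If $c_0$ is small, then \eqref{patch} implies $|X|,|Y| \le 1/(10N)$. On this bidisc,
\[
|\partial_Y E/t_1-1| \le \big( (1+|X|^2)^{N/2}-1 \big)+(1+|X|^2)^{N/2} \big( \cosh (N|Y|)-1 \big) \le 1/100 \, ,
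\]
and $|\Psi-\pi| \le \sum_{j>N/2} 2^{N/2}|X|^j \le 2^{-N}$. The point $(X,h(X))$ lies in the same bidisc. The result now
follows from
\[
\frac{D}{D'}=Z \, \frac{E(X,Y)-E(X,h(X))+\Psi(X)-\pi(X)}{\partial_Y E(X,Y)} \, . \qedhere
\]
\end{proof}

\subsection{Separating the tube from the singularities}

Let $\cU$ be the set of $\zeta \in \C^d$ such that $f$, as a function of $d$ variables, can be continued analytically
along the ray $(\omega+it,\eta)$ when $t$ decreases from $+\infty$ to $0$. This set is open and contains $\cT$. The
continuation defines a single-valued holomorphic function on $\cU$, still denoted $f$.

Given a small $\delta>0$, we let $L:=\log (1/\delta)$, and we let $N$ be the smallest odd integer greater than $3L$. In
particular $2^{-N} \le \delta^2$.

\begin{proposition}[Separation]
\label{separation}
There exist $\Lambda \ge 1$ and $C>0$ with the following property. For all small $\delta$, there is a finite family $\cF$
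of $\Lambda$-hyperbolic polynomials of degree at most $N$, and there are numbers $\alpha_D \in (0,1/2]$, such that
\begin{equation}
\label{cost}
\sum_{D \in \cF} \frac{\deg D}{\alpha_D} \le C \, L^{\kappa-2} \, .
\end{equation}
Moreover, if $|\tilde\zeta| \le 8$ and ${\rm dist} \, (\tilde\zeta,\C^d \setminus \cU) \le \delta^5$, then some
$D \in \cF$ satisfies $D'(\tilde\zeta) \ne 0$ and
\begin{equation}
\label{sector}
|\vartheta| \le C \, ,\qquad \Im \vartheta \le -\alpha_D \, |\vartheta|+C \, \delta^2 \, ,\qquad
\text{where } \vartheta:=(D/D')(\tilde\zeta) \, .
\end{equation}
\end{proposition}

For $d=3$, we need to know that near a real point, and on nearly real rays, continuation can only be obstructed just
below finitely many arcs.

\begin{lemma}[Local continuation]
\label{local}
Let $F$ be holomorphic and algebraic on $\cD:=\{(w,p) \in \C^2, \ \Im w>|\Im p|\}$. There exist $M \ge 2$, a finite set
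$\cG$ of arcs and $r>0$ with the following property. Assume that
\[
0<|(w,p)|<r \, ,\qquad |\Im (w,p)| \le r \, |(w,p)| \, ,\qquad \varphi \in [-r,r] \, ,
\]
and that $F$ cannot be continued along $(w+it e^{i\varphi},p)$ from $t=+\infty$ to $t=0$. Then $|w| \le 3M|p|$, and
$w-g(p) \in \cK$ for some $g \in \cG$ defined at $p$.
\end{lemma}

We postpone the proof of Lemma \ref{local} to the end of this paragraph and first deduce the proposition from it.

\begin{proof}[Proof of Proposition \ref{separation}]
$\bullet$ We first cover the real directions by finitely many charts, independently of $\delta$.

The open cone $\{|\Re \omega|>|\eta|\}$ lies in $\cU$, since $f(i,i\eta/\omega)$ provides the continuation there. It
contains the real directions with $\eta=0$.

Let $d=3$. After a rotation of $\eta$, any other real direction is that of $(\omega_*,0,1)$. We use the coordinates
\eqref{chart} and apply Lemma \ref{local} to $F(w,p):=f(w+\omega_*,p,1)$. The corresponding chart is the open cone
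$\{\Re \eta_2>0, \ |(w,p)|<r\}$, where $r$ is also small enough for Lemma \ref{arc} to apply to the arcs in $\cG$. By
homogeneity, continuing $f$ along $(\omega+it,\eta)$ amounts to continuing $F$ along $(w+it/\eta_2,p)$.

For $d=2$, after changing the sign of $\eta$ if necessary, we use in the same way $w:=\omega/\eta-\omega_*$ and
$F(w):=f(w+\omega_*,1)$. This algebraic function of one variable extends from the upper half-plane to a small disc slit
along $-i\R_+$. The chart is $\{\Re \eta>0, \ |w|<r\}$ with $r$ small.

By compactness, finitely many of these cones cover all $\zeta \ne 0$ for which $|\Im \zeta|/|\zeta|$ is small enough. In
each chart, the last component of $\eta$ has modulus at least $c|\zeta|$, and its argument is $O(|\Im \zeta|/|\zeta|)$.
\medskip

$\bullet$ Let $d=3$. We set $\theta:=c' N^{-3}$ and $\theta':=c'' \theta$, where $c'$ and then $c''$ are chosen small. The
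family $\cF$ consists of two groups.
\begin{itemize}
 \item[--] The linear forms $\omega \pm 4\eta_k$ and, for each chart, $\eta_2 (w \pm 2p)$. For these we take
 $\alpha_D:=c \, \theta'$.
 \item[--] For each chart and each of its arcs, the polynomials of Lemma \ref{arc} at the points
 $p_0=\pm r(1+\theta)^{-l}$, $l=0,1,\dots$, with $|p_0| \ge \delta^3$. For these we take $\alpha_D:=1/8$.
\end{itemize}
The first group contributes $O(L^3)$ to \eqref{cost}. The second one has $O(L^4)$ elements of degree $N$. This proves
\eqref{cost}, and $\Lambda$ does not depend on $\delta$.

Let $\zeta \notin \cU$ satisfy $|\zeta-\tilde\zeta| \le \delta^5$. For a form $D$ in the first group we have $D/D'=D$, so it is
enough to check \eqref{sector} at $\zeta$. It holds trivially if $|\zeta| \le \delta^2$. We assume $|\zeta|>\delta^2$ and
distinguish three cases.

{\it Case 1: $|\Im \zeta| \ge \theta'|\zeta|$.} Since $\zeta \notin \cT$, one of the forms $\omega \pm 4\eta_k$ has imaginary
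part at most $\Im \omega-2|\Im \eta| \le -|\Im \zeta|/2$. This form satisfies \eqref{sector}.

Outside Case 1, $\zeta$ belongs to one of the charts and $|\arg \eta_2| \le \theta/10$. If $|(w,p)| \le \delta^2$, then
$\eta_2(w+2p)=O(\delta^2)$ satisfies \eqref{sector}. We thus assume $|(w,p)|>\delta^2$.

{\it Case 2: $|\Im (w,p)| \ge \theta \, |(w,p)|$.} We have $(w,p) \notin \cD$, for otherwise the whole ray would lie in
$\cD$. Hence, for one choice of sign,
\[
\Im (w \pm 2p) \le -|\Im (w,p)|/2 \le -\theta \, |w \pm 2p|/5 \, .
\]
Multiplication by $\eta_2$ changes the argument by at most $\theta/10$, so $\eta_2(w \pm 2p)$ satisfies \eqref{sector}.

{\it Case 3: $|\Im (w,p)|<\theta \, |(w,p)|$.} Lemma \ref{local} gives $|w| \le 3M|p|$, and an arc $g$ such that
$w-g(p) \in \cK$. In particular $|p| \ge c \, \delta^2$. Since $|\Im g(p)| \le C|\Im p|$, we have
\[
|w-g(p)| \le 4 \, |\Im (w-g(p))| \le C \, \theta \, |p| \, .
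\]
One of the points $p_0$ satisfies $|p-p_0| \le C \theta |p|$. The coordinates $(w,p)$ of $\zeta$ and of $\tilde\zeta$ differ by
$O(\delta^3)$, which is smaller than $\theta|p|$. If $c'$ is small, $\tilde\zeta$ therefore satisfies \eqref{patch}, and
Lemma \ref{arc} gives
\[
(D/D')(\tilde\zeta)=\beta \, \eta_2 \, (w-g(p))+O(\delta^2) \, ,
\]
where $\eta_2,w,p$ refer to $\zeta$. As $|\arg (\beta \eta_2)| \le 1/8$ and $w-g(p) \in \cK$, we obtain \eqref{sector} with
$\alpha_D=1/8$.
\medskip

$\bullet$ Let $d=2$. We take for $\theta'$ a small constant, and for $\cF$ the forms $\omega \pm 4\eta$ together with the
form $\eta \, w$ of each chart. All $\alpha_D$ equal $c \, \theta'$, so \eqref{cost} holds. Case 1 is unchanged. Otherwise
$\zeta$ lies in a chart, and $-i/\eta$ belongs to the convex cone $\cK$. If we had $w \notin \cK$, the ray $w+it/\eta$ would
avoid $\cK$, hence the slit, and $\zeta$ would belong to $\cU$. Thus $w \in \cK$, and $\eta \, w$ satisfies \eqref{sector}.
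\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
Let $\Delta(w,p)$ be the product of the leading coefficient and the discriminant of an irreducible polynomial equation
for $F$. Then $F$ can be continued along any path which avoids $\{\Delta=0\}$, and all its determinations satisfy
$|F| \le C/|\Delta|$ near the origin.

In a small bidisc $|w|,|p|<r_0$, the zeros of $\Delta$ with $p \ne 0$ lie on finitely many Puiseux branches $w=h(p)$
through the origin. We call a branch {\it flat} if $h=O(|p|)$. The other ones satisfy $|h(p)/p| \to \infty$. We choose
$M \ge 2$ and decrease $r_0$ so that $|h| \le M|p|/2$ on the flat branches and $|h|>10M|p|$ on the other ones. The number
$r$ will be much smaller than all the constants that are fixed below.
\medskip

$\bullet$ We first show that the branches which are not flat are harmless. The function $G(w,v):=F(w,wv)$ is holomorphic
for $\Im w>|w|/2$ and $|v|<1/M$. Let $S$ be the disc $|w|<r_0$ slit along the closed half-line $-i\R_+$. The polynomial
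$\Delta(w,wv)$ has no zero on
\[
S \times \{1/(10M)<|v|<1/M\} \, .
\]
The fundamental group of this set is generated by a circle in the variable $v$, along which $G$ is single-valued. So $G$
extends to this set. Its Laurent coefficients of negative index in $v$ vanish for $\Im w>|w|/2$, hence on $S$.
Consequently $F$ can be continued throughout $\{w \in S, \ |w|>M|p|\}$.

Assume $|w|>3M|p|$, and let $w_t:=w+ite^{i\varphi}$. For $0 \le t \le 2|w|$ we have $|\Re w_t| \ge |w|/2$, so the ray stays
in the latter set. For $t \ge 2|w|$ it lies in the region where $G$ was first defined. The continuation is then possible.
\medskip

$\bullet$ Assume now $|w| \le 3M|p|$. Then $p$ is close in argument to one of the real half-axes, say the positive one; the
other case is symmetric. Each flat branch reads $h=g+ik$, where $g$ and $k$ are arcs. Let $g_1<\dots<g_m$ be the distinct
real parts $g$, ordered for small $p>0$. We put them in $\cG$. We suppose that $w-g_j(p) \notin \cK$ for $j=1,\dots,m$, and
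we construct the continuation.

Set $g_0:=-5Mp$, $g_{m+1}:=5Mp$ and $d_j:=g_{j+1}-g_j$. Since $w$ and $p$ are nearly real, the condition
$w-g_j(p) \notin \cK$ also holds for $j=0$ and $j=m+1$. We fix a small thin sector $\Sigma$ around the positive axis on
which each of the finitely many real series $\sigma=g_j$, $g_j-g_l$, $k$ satisfies
\begin{equation}
\label{thin}
|\sigma(p)-\sigma(|p|)| \le |\sigma(|p|)|/10 \, .
\end{equation}
For $p \in \Sigma$, let $\Gamma_p$ be the closed contour made of the half-circle $5Mp \, e^{i\phi}$, $0 \le \phi \le \pi$, and
of the zigzag
\[
\lambda=g_j(p)+\tau \, d_j(p) \, ,\qquad j=0,\dots,m \, ,
\]
where $\tau$ runs along the broken line from $0$ to $1$ through $(1-i)/2$. This contour lies in $|\lambda| \le 6M|p|$, so it
can only meet flat branches, and the half-circle meets none.

Consider a flat branch $h=g_l+ik$ with $l \le j$. On the $j$-th piece of the zigzag,
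\[
\lambda-h=(g_j-g_l)+\tau \, d_j-ik \, .
\]
For real $p$, the inequality $\Re \tau \ge |\tau|/\sqrt 2$ gives $|g_j-g_l|+|\tau d_j|+|k| \le 4|\lambda-h|$. By
\eqref{thin}, it follows that $|\lambda-h| \ge |\tau| \, d_j(|p|)/10$ for all $p \in \Sigma$. If $l>j$, the same bound holds
with $1-\tau$ in place of $\tau$. Thus $\Gamma_p$ avoids $\{\Delta=0\}$, except possibly at the points $g_j(p)$.

For real $p$, the function $F(\cdot,p)$ extends from the upper half-plane into each strip $g_j<\Re \lambda<g_{j+1}$,
$|\lambda|<6Mp$, because $\Delta$ has no zero there. This defines $F$ on $\Gamma_p$ and inside it, away from the points
$g_j$. Keeping the parameter on the contour fixed, we continue these boundary values holomorphically to all
$p \in \Sigma$. Let $W(\lambda,p):=\prod_{j=0}^{m+1} (\lambda-g_j(p))^{1+\deg \Delta}$. By the above lower bounds, $WF$ tends
to zero at the points $g_j$, locally uniformly in $p$. Hence
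\[
\widetilde F(w,p):=\frac{1}{2\pi i \, W(w,p)} \int_{\Gamma_p} \frac{(WF)(\lambda,p)}{\lambda-w} \, d\lambda
\]
is holomorphic for $p \in \Sigma$ and $w \notin \Gamma_p$. The connected open set
\[
{\mathcal O}:=\{p \in \Sigma \, , \ |w|<4M|p| \, , \ \Im w>M|p|\} \subset \cD
\]
does not meet the contours. On this set $\widetilde F=F$ for real $p$, by the Cauchy formula, and hence for all $p$.

It remains to follow the ray. Each point of the zigzag belongs to $g_j(p)+\cK$ for some $j$. Since $\cK$ is a convex cone
containing $-ie^{i\varphi}$, the ray $w_t$ avoids all the sets $g_j(p)+\cK$. For $t \le 2M|p|$ it also satisfies
$|w_t|<4M|p|$, so it avoids $\Gamma_p$. At $t=2M|p|$ it has reached ${\mathcal O}$, and it stays in $\cD$ afterwards. Thus
$\widetilde F$ provides the continuation.
\end{proof}

\subsection{Construction of the rational approximants}

The denominator $Q$ will be a product of the damped operators described in the introduction. The numerator comes from a
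weighted $\overline\partial$ problem, which is a standard device in polynomial and rational approximation, see for instance
\cite{ds}. We use the following theorem of {\sc H\"ormander} \cite[Theorem 4.4.2]{hormander}. If $\Phi$ is plurisubharmonic
on $\C^d$ and if $\varpi$ is a $\overline\partial$-closed $(0,1)$-form with $\int |\varpi|^2 e^{-\Phi}<\infty$, then
$\overline\partial v=\varpi$ has a solution such that
\begin{equation}
\label{dbar}
\int_{\C^d} |v|^2 \, e^{-\Phi} \, (1+|\zeta|^2)^{-2} \le \int_{\C^d} |\varpi|^2 \, e^{-\Phi} \, .
\end{equation}

\begin{proof}[Proof of Theorem \ref{approx}]
It is enough to consider small $\delta$. We take $\Lambda$ and $\cF$ from Proposition \ref{separation}, and we set
\[
K':=\{|\zeta| \le 2 \, , \ \Im \omega \ge \Lambda|\Im \eta|+\delta/2\} \, ,\qquad \sigma:=\delta/(2N) \, .
\]

$\bullet$ Let $\varrho$ be the distance to $\C^d \setminus \cU$. We choose a smooth function $\chi$, supported in
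$\{|\zeta| \le 8, \ \varrho \ge \delta^5/2\}$, equal to $1$ on $\{|\zeta| \le 7, \ \varrho \ge \delta^5\}$, and such that
$|\nabla \chi| \le C\delta^{-5}$. Then $\chi=1$ near $K'$.

We claim that $|f| \le \delta^{-C}$ on the support of $\chi$. Let $\ell$ be the leading coefficient of a polynomial equation
for $f$. Then $|\ell f| \le C$ on $\cU \cap \{|\zeta| \le 9\}$. If $\pi$ is a monic polynomial and $h$ is holomorphic on the
closed unit disc, Jensen's formula gives $|h(0)| \le \max_{|t|=1} |\pi h|$. We apply this on discs of radius $\delta^5/4$, in
a fixed direction at which the principal part of $\ell$ does not vanish. This proves the claim.
\medskip

$\bullet$ For $D \in \cF$, let $\mu$ range over the numbers $2^j \sigma/2$, $j \ge 0$, that do not exceed $C+1$, where $C$ is
the constant in \eqref{sector}. There are $O(L)$ such numbers. We form the pairs of polynomials
\[
(U,V):=\big( D-i(\mu+\sigma)D' \, , \ D+i(\mu-\sigma)D' \big) \, ,\qquad
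\frac{U}{V}=\frac{\vartheta^\flat-i\mu}{\vartheta^\flat+i\mu} \, ,\quad \vartheta^\flat:=\frac{D}{D'}-i\sigma \, .
\]
By Lemma \ref{multiplier}, $\Im \vartheta^\flat \ge 0$ on $K'$. Hence
\begin{equation}
\label{inside}
V \ne 0 \quad \text{and} \quad |U| \le |V| \qquad \text{on } K' \, .
\end{equation}
At a point where \eqref{sector} holds, we have on the contrary
\[
\Im \vartheta^\flat \le -\alpha_D|\vartheta|-\sigma/2 \le -\alpha_D \, |\vartheta^\flat| \, .
\]
In particular $\mu \le |\vartheta^\flat|<2\mu$ for one of our values of $\mu$. For that value,
\begin{equation}
\label{outside}
|U|^2-|V|^2=-4\mu \, |D'|^2 \Im \vartheta^\flat \ge 4\alpha_D \, \mu^2 \, |D'|^2 \ge \frac{\alpha_D}{3} \, |V|^2 \, .
\end{equation}

We attach to these pairs the exponent $n:=\lceil C_0 L/\alpha_D \rceil$, where $C_0$ is a large constant. We also add the
$d$ pairs $(U,V)=(\zeta_k,2)$, with exponent $n:=\lceil C_0 L \rceil$. They satisfy \eqref{inside}, and when
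$|\zeta| \ge 7$ one of them satisfies $|U| \ge 2|V|$. With products and sums over all pairs, we define
\[
Q:=\prod V^n \, ,\qquad \Phi:=2 \sum n \, \log \max (|U|,|V|) \, .
\]
The function $\Phi$ is plurisubharmonic. By \eqref{cost}, there is $m \le CL^\kappa$ such that $\deg Q \le m$ and
$e^\Phi=O(|\zeta|^{2m})$ at infinity. By \eqref{inside}, $|Q|^2 e^{-\Phi}=1$ on $K'$. By Proposition \ref{separation} and
\eqref{outside}, $|Q|^2 e^{-\Phi} \le \delta^{C_0/4}$ almost everywhere on the support of $\overline\partial \chi$.
\medskip

$\bullet$ We apply \eqref{dbar} to $\varpi:=\overline\partial (\chi fQ)=fQ \, \overline\partial \chi$. The right hand side of
\eqref{dbar} is at most $\delta^{C_0/4-C}$, where $C$ does not depend on $C_0$. The function $P:=\chi fQ-v$ is entire, and
$\int |P|^2 (1+|\zeta|)^{-2m-4}<\infty$. So $P$ is a polynomial of degree at most $m$. On $K'$ we have $f-P/Q=v/Q$, whence
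\[
\int_{K'} |f-P/Q|^2 \le 25 \, \delta^{C_0/4-C} \, .
\]
Each point of $K_\delta$ is the center of a ball of radius $c \, \delta$ contained in $K'$. The mean value inequality gives
$|f-P/Q| \le \delta$ on $K_\delta$, provided that $C_0$ is large enough.
\end{proof}

\section{Stable and accurate local boundary conditions}
\label{section3}

We now prove Theorem \ref{main}. We check that Theorem \ref{approx} applies to the transparent condition, we turn the
approximants into strictly dissipative conditions of the form \eqref{abc}, and we conclude with \eqref{energy}.

\subsection{The transparent condition}

Let $H(\zeta):=\omega I-B(\eta)$. In the exterior domain, where the initial data vanish, the transformed system reads
\begin{equation}
\label{ode}
A \, \partial_x \widehat u=i \, H(\zeta) \, \widehat u \, ,\qquad x>0 \, .
\end{equation}

\begin{lemma}
\label{transparent}
For $\zeta \in \cT$, the traces of the $L^2$ solutions to \eqref{ode} are the pairs such that
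$\widehat b=\cR(\zeta) \, \widehat a$, where $\|\cR(\zeta)\| \le 1$. The entries of $\cR$ are holomorphic, algebraic and
homogeneous of degree $0$, and $\cR(-\overline\zeta)=\overline{\cR(\zeta)}$.
\end{lemma}

\begin{proof}
On $\cT$, the Hermitian matrix $\Im H=\Im \omega \, I-B(\Im \eta)$ is positive definite. The block of $H$ on $\ker A$ is thus
invertible. Eliminating the corresponding components, we reduce \eqref{ode} to $\partial_x \tilde u=iG(\zeta)\tilde u$ for
$\tilde u=(\widehat u_+,\widehat u_-)$, where $G$ is rational and homogeneous of degree $1$.

The matrix $G$ has no real eigenvalue, because $H-\xi A$ is invertible for real $\xi$. By continuity from $\eta=0$, the
space of decaying solutions has the same dimension as $u_+$. These solutions satisfy
\[
|\widehat a|^2-|\widehat b|^2=2\int_0^\infty \widehat u^* (\Im H) \, \widehat u \, dx \ge 0 \, ,
\]
so their traces form the graph of a contraction $\cR$.

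The decaying space is the kernel of $\pi_+(G)$, where $\pi_+$ is the monic factor of the characteristic polynomial of $G$
whose roots lie in the upper half-plane. The coefficients of $\pi_+$ are holomorphic and algebraic. So are the entries of
$\cR$, by Cramer's rule. The remaining properties follow by rescaling and conjugating \eqref{ode}.
\end{proof}

\subsection{Construction of strictly dissipative local conditions}

\begin{proposition}
\label{realization}
There exist $c_1,\dots,c_d \in \R^{d-1}$ with the following property. For all $T \ge 1$ and $\nu \in (0,1/4]$, there is a
condition \eqref{abc} with velocities in $\{c_1,\dots,c_d\}$ and of size $J \le C \log^{\kappa(d-1)} (T/\nu)$, for which the
equation for $\psi$ is exponentially stable in $L^2$. Its transfer function $\widetilde\cR$, defined by
$\widehat b=\widetilde\cR \, \widehat a$, satisfies for real $\eta$
\begin{align}
\|\widetilde\cR(\zeta)\| &\le 1-\nu && \text{if } \Im \omega \ge 0 \, ,\label{contraction}\\
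\|\widetilde\cR(\zeta)-\cR(\zeta)\| &\le C \, \nu \, (1+|\zeta|)^{1/2} && \text{if } \Im \omega=1/T \, .\label{consistency}
\end{align}
\end{proposition}

\begin{proof}
$\bullet$ Let $\Lambda$ be such that Theorem \ref{approx} holds for all entries of $\cR$. We take for $c_1,\dots,c_d$ the
vertices of a simplex of $\R^{d-1}$ which contains the ball of radius $\Lambda$ centered at the origin. The symbols
$s_j:=-i(\omega-c_j \cdot \eta)$ of $\partial_t+c_j \cdot \nabla_y$ are linear coordinates on $\C^d$, and
\[
\Im \omega-\Lambda \, |\Im \eta| \ge \min_j \Re s_j \, .
\]
In the variables $z_j:=(1-s_j)/(1+s_j)$, the symbol $\cR$ becomes a holomorphic function $\cR^\sharp(z)$ on the open unit
polydisc, of norm at most $1$ and with real Taylor coefficients.

Let $\tau:=\nu^4/T$. If $|z_j| \le 1-\tau$, then $\Re s_j \ge \tau/2$ and $|s_j| \le 2/\tau$. After multiplication by $c\tau$,
which does not change $\cR$, the corresponding points $\zeta$ lie in $K_\delta$ with $\delta=c\tau^2/2$. We apply Theorem
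\ref{approx} to each entry and clear the denominators $1+z_j$. We obtain a matrix polynomial $P(z)$ and a scalar polynomial
$Q(z)$, of degree at most $m \le C\log^\kappa (T/\nu)$, such that
\[
Q(z) \ne 0 \quad \text{and} \quad \big\| P(z)/Q(z)-\cR^\sharp((1-\tau)z) \big\| \le \tau
\qquad \text{on the {\it closed} unit polydisc.}
\]
Averaging $P/Q$ with $\overline{(P/Q)(\overline z)}$, which at most doubles $m$, we may assume that $P$ and $Q$ are real and
that $Q(0)=1$. We define $\widetilde\cR:=(1-2\nu) \, P/Q$. Then \eqref{contraction} holds.

If $\Im \omega=1/T$ and $\eta$ is real, then $1-|z_j| \ge c \, T^{-1}(1+|\zeta|)^{-2}$. The Cauchy inequalities give
\[
\big\| \cR^\sharp(z)-\cR^\sharp((1-\tau)z) \big\| \le \min \big( 2,C\tau T (1+|\zeta|)^2 \big)
\le C \, \nu \, (1+|\zeta|)^{1/2} \, ,
\]
and \eqref{consistency} follows.
\medskip

$\bullet$ We realize $\widetilde\cR$ by a state space model of {\sc Roesser} type \cite{roesser}. Write $z=(z',z_d)$ and
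$X_0:=\widehat a/Q$. We take as unknowns the vectors $X_\beta:=z'^\beta X_0$, $0<|\beta| \le m$. Each of them is defined as the
product of a preceding one by some $z_j$.

Next, write $Q=\sum_l Q_l(z') \, z_d^l$. Each $Q_l(z')X_0$ is a linear combination of $X_0$ and the $X_\beta$. We add the
unknowns of the Horner scheme,
\[
Y_l:=z_d \, \big( Q_l(z')X_0+Y_{l+1} \big) \, ,\quad l=1,\dots,m \, ,\qquad Y_{m+1}:=0 \, ,
\]
and we do the same for $P$. Since $Q(0)=1$, the relation $Q_0(z')X_0+Y_1=\widehat a$ expresses $X_0$ in terms of $\widehat a$
and the unknowns. The vector $V$ of all unknowns has $J \le Cm^{d-1}$ components, and our relations take the form
\[
V=Z \, ({\sf A}V+{\sf B} \, \widehat a) \, ,\qquad \widehat b={\sf C}V+{\sf D} \, \widehat a \, .
\]
Here ${\sf A},{\sf B},{\sf C},{\sf D}$ are real and constant, and $Z$ is diagonal with entries among the $z_j$. When
$\widehat a=0$, these relations give $Q(z)X_0=0$. Hence $I-Z{\sf A}$ is invertible on the closed polydisc. In particular,
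$I+{\sf A}$ is invertible.

Let $S$ be obtained from $Z$ by replacing each $z_j$ with $s_j$, and let $\widehat\psi:=(I+{\sf A})V+{\sf B} \, \widehat a$. Our
relations become
\[
S \, \widehat\psi=\widehat\psi-2V \, ,\qquad V=(I+{\sf A})^{-1} (\widehat\psi-{\sf B} \, \widehat a) \, ,\qquad
\widehat b={\sf C}V+{\sf D} \, \widehat a \, .
\]
This is the transform of a system \eqref{abc}. If $\widehat a=0$ and a source $\phi$ is added to the first equation, then
$(I-Z{\sf A})V=(I+S)^{-1}\phi$. By compactness of the closed polydisc, the resolvent of the equation for $\psi$ is uniformly
bounded for $\Im \omega \ge 0$. For a semigroup on a Hilbert space, this implies exponential stability by the
{\sc Gearhart}-{\sc Pr\"uss} theorem \cite{pruss}.
\end{proof}

\subsection{End of the proof}

\paragraph{Stability.} We use the condition given by Proposition \ref{realization}. By \eqref{contraction}, the Plancherel
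theorem and causality, it defines a map $a \mapsto b$ such that $\|b\|_t \le (1-\nu)\|a\|_t$ for all $t$. By \eqref{energy}, the
interior problem defines an affine map $b \mapsto a$ with Lipschitz constant at most $1$. The contraction principle gives a
unique solution to the coupled problem, and
\[
\forall \, t \ge 0 \, ,\quad \|u(t)\|_{L^2(\Omega)}^2+\nu \, \|a\|_t^2 \le \|u_0\|_{L^2(\Omega)}^2 \, .
\]
Thus $a,b \in L^2(\R_+ \times \R^{d-1})$. Since the equation for $\psi$ is exponentially stable, $\psi(t)$ is bounded in $L^2$.

\paragraph{Accuracy.} Let $u_0 \in H^1(\R^d)$ vanish outside $\Omega$. The first derivatives of $u^\ex(t)$ are bounded in $L^2$
by $C\|u_0\|_{H^1}$. The restriction of $e^{-t/T}u^\ex$ to $x>0$, extended by zero for $t<0$, therefore belongs to $H^1$ in all
variables. The trace theorem gives
\[
\|e^{-t/T} a^\ex\|_{H^{1/2}(\R \times \R^{d-1})}^2 \le C \, T \, \|u_0\|_{H^1}^2 \, .
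\]
By Lemma \ref{transparent}, $\widehat b^\ex=\cR \, \widehat a^\ex$. The error $v:=u-u^\ex$ has zero initial data, and its traces
satisfy
\[
\widehat b_v=\widetilde\cR \, \widehat a_v+\widehat g \, ,\qquad \widehat g:=(\widetilde\cR-\cR) \, \widehat a^\ex \, .
\]
For $t \le T$, we deduce from \eqref{energy} and \eqref{consistency} that
\begin{equation}
\label{error}
\|v(t)\|_{L^2(\Omega)}^2 \le \big( (1-\nu)\|a_v\|_t+\|g\|_t \big)^2-\|a_v\|_t^2 \le \frac{\|g\|_T^2}{\nu}
\le C \, \nu \, \|e^{-t/T} a^\ex\|_{H^{1/2}}^2 \, .
\end{equation}
We choose $\nu:=c \, \eps^2/T$. Since $\kappa(d-1)$ equals $2$ or $14$, the upper bounds in Theorem \ref{main} follow.

\begin{remark}
The equations inside $\Omega$ enter the stability proof and \eqref{error} only through the solvability of the interior
problem and the balance \eqref{energy}. Both conclusions therefore persist, with the same boundary condition, when $\Omega$
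contains heterogeneities or obstacles for which these two facts hold.
\end{remark}

\paragraph{The lower bound.} Consider the system \eqref{wave} with an energy stable and $(\eps,1/\eps)$-accurate condition of
size $J$. Its transfer function $\widetilde\cR$ is rational, of degree at most $J$ in $\omega$. Let $\gamma:=\sqrt\eps$. We fix
$\omega \in [1,2]+i\gamma$, discarding the finitely many values for which the transformed equation for $\psi$ is singular at
$\eta=1$. We let $\xi:=\sqrt{\omega^2-\eta^2}$, with $\Im \xi>0$.

We fix a smooth function $\chi$ supported in $(-1,0)$, with integral $1$. For $\phi \in L^2(1,2)$, we take the data whose Fourier
transform in $y$ is
\[
\phi(\eta) \, \chi(x) \, e^{i\xi x} \, A \, (1,\cR(\omega,\eta))^T \, .
\]
Complex data are allowed, by linearity. We have $\|u_0\|_{H^1} \le C\|\phi\|_{L^2}$. At the frequency $\omega$, the transform of the
exact solution is $\phi \, (\int_{-\infty}^x \chi) \, e^{i\xi x}(1,\cR)^T$, so that $\widehat a^\ex=\phi$. The transform of the error is
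$\widehat v=\widehat b_v \, e^{-i\xi x}(\cR,1)^T$, and the boundary condition reads
\[
(\widetilde\cR-\cR) \, \phi=(1-\widetilde\cR \, \cR) \, \widehat b_v \, .
\]
Using accuracy for $t \le 1/\eps$ and stability afterwards, we get
\[
\|\widehat b_v\|_{L^2(1,2)} \le C\int_0^\infty e^{-\gamma t} \, \|v(t)\|_{L^2(\Omega)} \, dt
\le \frac{C}{\gamma} \, (\eps+e^{-\gamma/\eps}) \, \|\phi\|_{L^2} \le C\sqrt\eps \, \|\phi\|_{L^2} \, .
\]
Now $|1-\widetilde\cR \, \cR| \le 2+|\widetilde\cR-\cR|$, and $\phi$ is arbitrary. For small $\eps$, it follows that
$|\widetilde\cR-\cR| \le C\sqrt\eps$ for almost all $\eta \in (1,2)$, and at $\eta=1$ by continuity. Since $\cR(\cdot,1)$ is H\"older
continuous with exponent $1/2$,
\[
\forall \, \lambda \in [1,2] \, ,\quad
\big| \widetilde\cR(\lambda+i\gamma,1)-\lambda+\sqrt{\lambda^2-1} \, \big| \le C \, \eps^{1/4} \, .
\]
For $|s| \le 1/2$ and $\lambda=(1+s^2)/(1-s^2)$, we have $2|s|=1+s^2-(1-s^2)(\lambda-\sqrt{\lambda^2-1})$. Taking real parts and
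rescaling, we obtain a real rational function of degree $n \le C(J+1)$ which approximates $|s|$ on $[-1,1]$ within
$C\eps^{1/4}$. By \cite{newman}, the error of any rational approximation of degree at most $n$, $n \ge 5$, is at least
$e^{-9\sqrt n}/2$. Hence $J \ge c\log^2(1/\eps)$, and Theorem \ref{main} is proved. \qed

\section{Conclusion and perspectives}

For a plane boundary, neither anisotropy nor backward waves prevent the existence of stable local absorbing conditions of
polylogarithmic size. The proof never has to recognize outgoing waves from their phase. It uses only that the transparent
symbol is algebraic, homogeneous and contractive on a tube.

Theorem \ref{main} is an existence result. We have not estimated the entries of the matrices $E_1,\dots,E_4$, and the
realization by monomials is unlikely to be well conditioned. The exponent $14$ reflects the short patches in Lemma \ref{arc} and
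this crude realization. We do not know the optimal exponent for $d=3$.

The restriction $d \le 3$ comes from Proposition \ref{separation}, where the singular set is described by Puiseux series. Higher
dimensions would require a version of Lemma \ref{arc} along curved strata. Finally, we have not treated domains with edges or
corners. Finding corner conditions for the unknowns $\psi$ that preserve both stability and accuracy is the natural next step.

\end{document}
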